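\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\setlist[itemize]{noitemsep,topsep=3pt}

\newcommand{\Spec}{\mathit{Spec}}
\newcommand{\Sch}{\mathit{Sch}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\DeclareMathOperator*{\E}{\mathbf E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\syn}{syn}
\DeclareMathOperator{\rep}{rep}

\title{Quantum passes versus classical passes\\ in approximating the spectrum of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

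\begin{document}
\maketitle

\begin{abstract}
In 2018 Cohen-Steiner, Kong, Sohler and Valiant showed that $2^{O(1/\eps)}$ short random walks determine the spectrum of a graph up to Wasserstein error $\eps$. Their method gives a streaming algorithm with $O(1/\eps)$ passes and $2^{O(1/\eps)}\log n$ bits of memory. Exponential lower bounds have since been proved for algorithms that sample or query the graph. For streaming algorithms, which read every edge in every pass, a polynomial dependence on $1/\eps$ remained possible.

We rule it out. Already for $4$-regular graphs, the number of passes times the memory must be $2^{\Omega(1/\eps)}$ for all $\eps=\Omega(1/\log n)$. A quantum algorithm needs only $O(1/\eps)$ passes and $O(\eps^{-3}\log n)$ qubits. At error $\Theta(1/\log n)$ the quantum cost is thus poly-logarithmic, while the classical cost is $\tilde\Omega(n^{1/4})$ for any number of passes, even if the edges arrive in random order. Similar separations hold for the graph energy and for every Schatten norm whose index is not an even integer.
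\end{abstract}

\section{Introduction}

Data streams are among the few settings where a quantum computer can be \emph{proved} to need exponentially fewer resources than a classical one. A streaming algorithm reads its input sequentially, possibly several times, and is charged for the \emph{passes} that it makes and for the \emph{memory} that it keeps.

Two things make a separation in this model more convincing. The problem should be one that had been studied for its own sake, and the classical lower bound should survive when more passes are allowed. Earlier work has approached these goals as follows.
\begin{itemize}
\item Le Gall~\cite{LG06} and Gavinsky, Kempe, Kerenidis, Raz and de Wolf~\cite{GKKRW08} gave exponential separations in \emph{one pass}, for problems designed for that purpose.
\item Montanaro~\cite{Mon16} and Hamoudi and Magniez~\cite{HM19} gave \emph{polynomial} multi-pass advantages for frequency moments, and Kallaugher~\cite{Kal21} gave a polynomial one-pass advantage for counting triangles.
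\item In 2024 Kallaugher, Parekh and Voronova~\cite{KPV24} gave an exponential one-pass advantage for approximating the \emph{maximum directed cut}. It disappears when the classical algorithm may make a constant number of passes~\cite{SSSV25}.
\item In 2026 exponential savings in memory were obtained for \emph{entropy estimation}~\cite{FXLGL26} and for \emph{random streams}~\cite{BDJ26}. Wu and Yang~\cite{WY26} separated one quantum pass from many classical ones via \emph{optimal polynomial intersection}, an algebraic optimisation problem.
\end{itemize}

We study the problem of approximating the \emph{spectrum} of a graph: the eigenvalue distribution of its normalised adjacency matrix must be found up to Wasserstein distance $\eps$. This problem has a history of its own.
\begin{itemize}
\item In 2018 Cohen-Steiner, Kong, Sohler and Valiant~\cite{CKSV18} solved it with $2^{O(1/\eps)}$ random walks of length $O(1/\eps)$. One pass can advance all the walks by one step, so $O(1/\eps)$ passes and $2^{O(1/\eps)}\log n$ bits suffice.
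\item In 2023 Jin, Musco, Sidford and Singh~\cite{JMSS23} asked whether the exponential is necessary. They showed that it is for \emph{non-adaptive random walks} in weighted graphs. Peng, Wang, Yang and Yang~\cite{PWYY26} later treated unweighted graphs.
\item In 2026 Li, Liao and Yang~\cite{LLY26} showed an exponential quantum advantage for algorithms that make \emph{local queries} to the graph.
\item For \emph{streams}, Li and Woodruff~\cite{LW16} proved one-pass lower bounds for spectral functions of sparse matrices, such as the Schatten norms. Multi-pass bounds for these and related quantities were obtained from cycle counting~\cite{AKSY20,AN21}. Those instances become easy once there are enough passes to walk around a cycle, and $\mathrm{poly}(1/\eps)$ passes are enough.
\end{itemize}
None of these results excludes a classical streaming algorithm with $\mathrm{poly}(1/\eps)$ passes and $\mathrm{poly}(1/\eps,\log n)$ memory.

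In this work we exclude it. A randomised algorithm with $p$ passes and $s$ bits of memory must have
\[
p\cdot s\ \ge\ \min\left\{2^{\Omega(1/\eps)},\ \Omega\!\left(n^{1/4}/\log^2n\right)\right\}
\]
on simple unweighted $4$-regular graphs (Theorem~\ref{t_low}). So the algorithm of~\cite{CKSV18} has the right dependence on $\eps$, up to the constant in the exponent. The same bound holds for the communication between two players who split the edges. A quantum algorithm, on the other hand, solves the problem on arbitrary graphs with $O(1/\eps)$ passes and $O(\eps^{-3}\log n)$ qubits (Theorem~\ref{t_up}). We do not know of an earlier exponential gap in $p\cdot s$ for a standard graph estimation problem.

The contribution of this work is the lower bound; the quantum algorithm is assembled from known parts. Section~\ref{s_model} defines the problems. Section~\ref{ss_int} describes the argument and names the sources of its ingredients.

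\section{Preliminaries}

Entropies are measured in nats. For a random variable $W$ with values in a finite set $\Omega$, its \emph{deficit} given $W'$ is
\[
\Delta(W\mid W')=\ln|\Omega|-H(W\mid W').
\]
The deficit obeys the chain rule $\Delta(W_1,W_2\mid W')=\Delta(W_1\mid W')+\Delta(W_2\mid W_1,W')$, and it does not decrease when we condition on more variables. By Pinsker's inequality, the statistical distance of $W$ from uniform is at most $\sqrt{\Delta(W)/2}$. Relative entropy is at most the $\chi^2$-divergence, so for a random sign $\xi$,
\begin{equation}\label{m_bit}
\Delta(\xi\mid W)\le\E\left[\E[\xi\mid W]^2\right].
\end{equation}

For $a:\pmo^t\to\mathbb R$ let $\hat a(I)=\E_x[a(x)\prod_{i\in I}x_i]$ and $\|a\|_q=(\E_x|a(x)|^q)^{1/q}$, where $x$ is uniform.

\begin{fact}[Hypercontractivity~\cite{Bon70,Bec75}]\label{f_hyp}
For $\rho\in[0,1]$, $\ \sum_I\rho^{|I|}\hat a(I)^2\le\|a\|_{1+\rho}^2$.
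\end{fact}

We need a conditional form of the standard ``level-two inequality'' (cf.~\cite[Chapter~9]{OD14}).

\begin{claim}\label{c_two}
Let $d\ge1$, and let $(W,\xi)$ take each value in $\Omega\times\pmo^t$ with probability at most $e^d/(|\Omega|2^t)$. Then
\[
\sum_{i<j}\Delta(\xi_i\xi_j\mid W)\le37d^2.
\]
\end{claim}

\begin{proof}
Let $a$ be a probability density with respect to the uniform measure on $\pmo^t$, with $a\le e^h$ for some $h\ge1$. Then $\|a\|_{1+\rho}^{1+\rho}\le e^{h\rho}$, and Fact~\ref{f_hyp} with $\rho=1/h$ gives
\[
\sum_{|I|=2}\hat a(I)^2\le\rho^{-2}e^{2h\rho}=e^2h^2.
\]
Put $b(w)=|\Omega|\Pr[W=w]$ and $\lambda(w)=\max\{0,\ln(1/b(w))\}$. Given $W=w$, the density of $\xi$ is at most $e^d/b(w)\le e^{d+\lambda(w)}$. By~\eqref{m_bit}, the sum in the claim is at most $e^2\E(d+\lambda(W))^2$. Since $\Pr[\lambda(W)>u]\le e^{-u}$ for all $u\ge0$, this is at most $e^2(d^2+2d+2)\le37d^2$.
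\end{proof}

For probability measures $\sigma,\nu$ on $[-1,1]$, the \emph{Wasserstein distance} $W_1(\sigma,\nu)$ is the supremum of $\int\phi\,d\sigma-\int\phi\,d\nu$ over $1$-Lipschitz functions $\phi$. The Chebyshev polynomials are defined by $T_j(\cos\theta)=\cos j\theta$.

\begin{fact}[Moment matching~\cite{MMRS25}]\label{f_mom}
There is an absolute constant $c_0$ such that for all $\sigma,\nu$ and $J\ge1$,\footnote{If $\phi$ is $1$-Lipschitz and $\phi(\cos\theta)=\sum_jc_j\cos j\theta$, then $\sum_j j^2c_j^2\le2$ by Parseval's identity. Convolution with the Jackson kernel changes this function by $O(1/J)$, removes all frequencies above $J$ and increases no $|c_j|$. The fact then follows from the Cauchy--Schwarz inequality.}
\[
W_1(\sigma,\nu)\le\frac{c_0}J+c_0\left(\sum_{j=1}^J\frac1{j^2}\Big(\int T_j\,d\sigma-\int T_j\,d\nu\Big)^2\right)^{1/2}.
\]
\end{fact}

\section{Graph streams}\label{s_model}

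The input is a simple graph $G$ on $\{1,\dots,n\}$ without isolated vertices. In every \emph{pass} the algorithm sees each edge once, and the order is the same in all passes. The order is adversarial unless we speak of \emph{random order}, in which case it is uniform. The answer is a function of the final content of the memory and of the random coins. For every graph it must be correct with probability at least $2/3$.

A \emph{classical} algorithm keeps $s$ bits between consecutive edges. It may be non-uniform, it has unlimited time, and its coins are stored for free. A \emph{quantum} algorithm keeps $s$ qubits and measures them at the end. On seeing an edge it applies an operation determined by that edge and by the number of the pass, and it may also apply fixed operations between passes.

In the \emph{two-party} version of a problem the edges are partitioned between Alice and Bob, who share randomness and interact freely. One of them gives the answer. A streaming algorithm with $p$ passes and memory $s$ yields a protocol of cost at most $(2p-1)s$.

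Let $A$ be the adjacency matrix of $G$, let $d_v$ be the degree of $v$, and let $M_{uv}=A_{uv}/\sqrt{d_ud_v}$. The \emph{spectral density} $\sigma_G$ is the uniform distribution on the $n$ eigenvalues of $M$, counted with multiplicity. It is supported on $[-1,1]$.

\begin{definition}[$\Spec$ and $\Sch$]
In $\Spec_\eps$ one must output a probability measure $\nu$ on $[-1,1]$ with $W_1(\nu,\sigma_G)\le\eps$. In $\Sch_{\alpha,\eps}$, where $\alpha>0$, one must approximate the Schatten norm $(\sum_i|\lambda_i(A)|^\alpha)^{1/\alpha}$ within a factor of $1\pm\eps$.
\end{definition}

The norm for $\alpha=1$ is the nuclear norm of $A$, also called the \emph{energy} of $G$.

\subsection{Intuition behind the hard graphs and their analysis}\label{ss_int}

A quantum walk estimates the $j$th Chebyshev moment of $\sigma_G$ in $j$ steps, and each step takes a few passes. To show that no classical algorithm can keep up, we hide a hard question in a single Chebyshev moment, of order $\ell=\Theta(1/\eps)$.

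The question is whether two reflections almost commute. One is diagonal in the standard basis, with signs $f$, and the other is diagonal in the Fourier basis of $\mathbb F_2^m$, with signs $g$. They commute if $f$ is constant on the cosets of a subspace $S$ and $g$ is constant on the cosets of $S^\perp$, and they are far from commuting if $f$ and $g$ are random. The use of a hidden subspace to make a normalised trace hard goes back to Shepherd~\cite{She10}; query lower bounds for such traces are given in~\cite{JLSWZ26,ZS26}. We write the commutator as a product of $\ell=O(m)$ sparse matrices and arrange them around a cycle, as in~\cite{JW07,JLSWZ26}. A two-fold cover~\cite{BL06} then turns the signs into unweighted edges. Every sign is split into two random factors, one for Alice and one for Bob.

As it stands, this instance is easy for a streaming algorithm. A function that is constant on the cosets of $S$ satisfies parity constraints that do not depend on $S$: for example, the product of all its values is $+1$. Checking such a constraint takes many queries, but only one pass and one bit. We must therefore add noise, enough to destroy the long parities but not enough to spoil the commutation.

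For a \emph{single} hidden shift, noise was used in this way by Gavinsky~\cite{Gav16}. His argument treats the noise as erasure (cf.~\cite{Sam16}), charges the entropy deficit to pairs of coordinates, and finishes with the level-two inequality. We need these three steps too. The difficulty is that our cosets have exponentially many elements, so the constraints are far from forming a matching. We deal with it by building $S$ one dimension at a time and by adding a little noise \emph{at every scale}: whole cosets of the intermediate subspaces are resampled. Conditioned on the lower scales, each scale is a random matching. The dependence between $S$ and $S^\perp$ is removed by one further use of the chain rule.

\section{Solving $\Spec$ with quantum passes}

We run Szegedy's walk~\cite{Sze04} and implement its queries by passes, in the manner of~\cite{Mon16,HM19}. For an algorithm in the query model, see~\cite{LLY26}.

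\paragraph{One step of the walk:}
We use three registers $\ket{v,i,z}$ and a counter, each of $\lceil\log_2(n+1)\rceil$ qubits. Number the neighbours of each vertex in the order in which they appear in the stream. The following three unitaries on $\ket{v,i,z}$ take two passes each. In the first pass the counter, initially $0$, is incremented whenever the current edge contains $v$. In the second pass it is decremented in the same way, and so it returns to $0$.
\begin{itemize}
\item $P_1$ applies to $i$ a unitary that maps $\ket0$ to $d_v^{-1/2}\sum_{i=1}^{d_v}\ket i$. This is done between the passes, when the counter holds $d_v$. (If $v$ is not a vertex, nothing is done.)
\item $P_2$ XORs the $i$th neighbour of $v$, if there is one, into $z$. This is done at the edge that raises the counter to $i$.
\item $P_3$ XORs the position of $z$ among the neighbours of $v$, if it has one, into $i$. This is done at the edge $\{v,z\}$, right after the increment.
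\end{itemize}
Their inverses are implemented in the same way. So $P=P_3P_2P_1$ and $P^{-1}$ take six passes each. Define an isometry $E$ on $\mathbb C^n$ by
\[
E\ket v=P\ket{v,0,0}=d_v^{-1/2}\sum_{u\sim v}\ket{v,0,u}.
\]
Let $F$ swap the first and the third registers. Then $E^\dagger FE=M$. Put $\Pi=\sum_{v=1}^n\ket{v,0,0}\bra{v,0,0}$ and
\[
W=(2EE^\dagger-I)F=P(2\Pi-I)P^{-1}F.
\]
We have $(W+W^{-1})E=(2EE^\dagger-I)FE+FE=2EM$. Hence the matrices $E^\dagger W^jE$ satisfy the Chebyshev recurrence, with initial values $I$ and $M$, and
\[
E^\dagger W^jE=T_j(M).
\]
A controlled application of $W$ takes twelve passes, as only $2\Pi-I$ and $F$ need to be controlled.

\paragraph{Algorithm for $\Spec_\eps$:}
Pick a uniformly random $v$, prepare $E\ket v$ and apply the Hadamard test to $W^j$. The outcome is a sign with expectation $\frac1n\tr T_j(M)=\int T_j\,d\sigma_G$. For each $j\le J=\lceil2c_0/\eps\rceil$, perform $R=\lceil96c_0^2/\eps^2\rceil$ independent tests and let $\tilde m_j$ be their average. All tests run in parallel, in $O(J)$ passes and on $O(JR\log n)$ qubits. Output a probability measure $\nu$ on $[-1,1]$ that minimises
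\[
\mathrm{err}(\nu)=\Big(\sum_{j\le J}j^{-2}\big(\tilde m_j-\textstyle\int T_j\,d\nu\big)^2\Big)^{1/2}.
\]
Since $\E[\mathrm{err}(\sigma_G)^2]\le2/R$, with probability at least $2/3$ we have $\mathrm{err}(\nu)\le\mathrm{err}(\sigma_G)\le\sqrt{6/R}$. In that case the triangle inequality and Fact~\ref{f_mom} give $W_1(\nu,\sigma_G)\le c_0/J+2c_0\sqrt{6/R}\le\eps$.

\paragraph{Algorithm for $\Sch_{\alpha,\eps}$:}
If $G$ is $d$-regular, then $\sum_i|\lambda_i(A)|^\alpha=nd^\alpha\int|x|^\alpha d\sigma_G$. As $\int x^2d\sigma_G=1/d$, this integral is at least $\min\{1/d,d^{-\alpha/2}\}$. Replacing $\sigma_G$ by $\nu$ changes it by at most $\max\{1,\alpha\}\cdot W_1(\nu,\sigma_G)^{\min\{1,\alpha\}}$. So it is enough to solve $\Spec$ with error $\mathrm{poly}(\eps)$.

\begin{theorem}\label{t_up}
$\Spec_\eps$ has a quantum algorithm with $O(1/\eps)$ passes and $O(\eps^{-3}\log n)$ qubits. For fixed $\alpha$ and $d$, $\Sch_{\alpha,\eps}$ on $d$-regular graphs has a quantum algorithm with $\mathrm{poly}(1/\eps)$ passes and $\mathrm{poly}(1/\eps)\cdot\log n$ qubits.
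\end{theorem}

\section{Solving $\Spec$ with classical passes}

This section and the next are devoted to the lower bound.

\begin{theorem}\label{t_low}
There is a constant $c>0$ such that the following holds for all $\eps\le c$ and $n\ge1/c$. Suppose that a classical algorithm with $p$ passes and $s$ bits solves $\Spec_\eps$ on $4$-regular graphs with $n$ vertices.
\begin{enumerate}[label=(\alph*),noitemsep,topsep=3pt]
\item Then $p\cdot s\ge c\cdot\min\{2^{c/\eps},\,n^{1/4}/\log^2n\}$. The same bound holds for the cost of a randomised two-party protocol.
\item If $\eps\le c/\log n$, then $p\cdot s\ge c\cdot n^{1/4}/\log^2n$, even if the algorithm only works in random order.
\end{enumerate}
If $\alpha>0$ is not an even integer, then the same is true of $\Sch_{\alpha,\eps}$, with $c$ depending on $\alpha$ and with $\eps^{1/(1+\alpha)}$ in place of $\eps$ in (a) and (b).
\end{theorem}

Fix an integer $k\ge4$ and a noise rate $\eta\in(0,1)$. Let $m=2k$, $V=\mathbb F_2^m$ and $N=|V|=4^k$. Let $\cZ=\pmo^V\times\pmo^V$, a group under pointwise multiplication.

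A chain of subspaces $\{0\}=S_0\subset S_1\subset\dots\subset S_k$ with $\dim S_j=j$ defines a forest of binary trees. Its nodes at \emph{level} $j$ are the cosets of $S_j$, and the parent of a coset of $S_j$ is the coset of $S_{j+1}$ that contains it. The leaves are the points of $V$, and the roots are the cosets of $S_k$.

\begin{definition}[The distributions $\mu_0$ and $\mu_1$]
Let $\mu_0$ be uniform on $\cZ$. A sample $(f,g)\sim\mu_1$ is produced as follows.
\begin{itemize}
\item Choose a uniformly random $k$-dimensional subspace $S$ of $V$. Choose a uniformly random chain ending in $S$ and a uniformly random chain ending in $S^\perp$. They define two forests.
\item In both forests, \emph{cut} every non-root node from its parent, independently with probability $\eta$.
\item Give every connected component an independent uniform sign. Let $f(x)$ be the sign of the component of the leaf $x$ in the first forest, and let $g(x)$ be the same in the second.
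\end{itemize}
Write $\omega$ for the outcome of the first two items. Given $\omega$, the pair $(f,g)$ is uniform on a subgroup $L_\omega$ of $\cZ$. For $X\in\cZ$, the \emph{syndrome} $\syn_\omega(X)$ is the image of $X$ in $\cZ/L_\omega$.
\end{definition}

Let $H_i$ be the orthogonal $N\times N$ matrix that applies the Hadamard gate to coordinate $i$, and let $Q=H_1\cdots H_m$. For $h\in\pmo^V$ let $D_h$ be the diagonal matrix with entries $h(x)$. Put
\[
U(f,g)=(QD_gQD_f)^2,\qquad\tau_r=\frac1N\tr U(f,g)^r.
\]
The matrix $U(f,g)$ is orthogonal, so $|\tau_r|\le1$.

\subsection*{Proof outline}
\begin{itemize}
\item In Step 1 we show that the traces $\tau_r$ tell $\mu_1$ from $\mu_0$.
\item In Step 2 we show that a short protocol cannot do so when the sample is split between the players.
\item In Step 3 we build a $4$-regular graph whose spectral density reveals the traces.
\item In Step 4 we let the players stream that graph, which proves Theorem~\ref{t_low}.
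\end{itemize}

\subsection*{Step 1}
The matrix $U(f,g)$ has small trace under $\mu_0$, and under $\mu_1$ it fixes most of the space. Formally:

\begin{lemma}\label{l_trace}
Under $\mu_0$, $\ \Pr[\tau_1>1/2]\le12/N$. Under $\mu_1$, with probability at least $99/100$ we have $\tau_r\ge1-800k\eta$ for all $r\ge1$.
\end{lemma}

\begin{proof}
The $(x,y)$ entry of $QD_gQ$ is $\hat g(x+y)$, where $\hat g(u)=\E_w[g(w)(-1)^{u\cdot w}]$. Therefore
\[
\tau_1=\sum_{u\in V}\hat g(u)^2\,\gamma(u),\qquad\text{where }\gamma(u)=\E_x[f(x)f(x+u)].
\]
As $\sum_u\hat g(u)^2=1$, convexity gives $\tau_1^2\le\sum_u\hat g(u)^2\gamma(u)^2$. Under $\mu_0$ the functions $f$ and $g$ are independent, $\E\hat g(0)^2=1/N$, and $\E\gamma(u)^2=2/N$ for $u\ne0$. So $\E\tau_1^2\le3/N$, and the first statement follows.

Under $\mu_1$, let $f^*(x)$ be the sign given to the component of the root above $x$, and define $g^*$ likewise. Then $f^*$ is constant on the cosets of $S$. Also $g^*$ is constant on the cosets of $S^\perp$, so its Fourier transform is supported on $S$. Thus $QD_{g^*}Q$ has non-zero entries only at pairs $(x,y)$ with $f^*(x)=f^*(y)$, and it commutes with $D_{f^*}$. Both matrices are involutions, so $U(f^*,g^*)=I$.

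We have $f(x)=f^*(x)$ unless one of the $k$ edges above $x$ is cut, and similarly for $g$. Replacing the four diagonal factors one at a time, we get
\[
\E\rank(U(f,g)-I)\le2\E|\{x:f(x)\ne f^*(x)\}|+2\E|\{x:g(x)\ne g^*(x)\}|\le4k\eta N.
\]
So with probability at least $99/100$, at most $400k\eta N$ eigenvalues of $U(f,g)$ differ from $1$. They have modulus $1$, which gives the second statement.
\end{proof}

\subsection*{Step 2}
Let Alice receive a uniformly random $X\in\cZ$ and let Bob receive $Y=X\cdot Z$, where $Z\sim\mu_b$ is independent of $X$. Denote the distribution of $(X,Y)$ by $\bar\mu_b$. The players cannot find $b$ cheaply. Formally:

\begin{lemma}\label{l_com}
The acceptance probabilities of a randomised protocol of cost $C$ under $\bar\mu_0$ and under $\bar\mu_1$ differ by at most
\[
\frac1{100}+\frac{18\,(C+5)}{\eta\,2^{k/2}}.
\]
\end{lemma}

The reason is that a large set says almost nothing about a random syndrome. The next lemma is proved in Section~\ref{s_ent}.

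\begin{lemma}\label{l_ent}
Let $d\ge1$, and let $X$ be uniform on a set $\cA\subseteq\cZ$ with $|\cA|\ge e^{-d}|\cZ|$. Then
\[
\E_\omega\,\Delta(\syn_\omega(X))\le\frac{148\,d^2}{\eta^2\,2^k}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l_com}]
By averaging we may assume that the protocol is deterministic. It partitions $\cZ\times\cZ$ into at most $2^C$ rectangles, with a fixed answer on each. Note that $\bar\mu_0$ is uniform. Let $d=C+5$, and call a rectangle \emph{small} if its $\bar\mu_0$-measure is below $e^{-d}$. The small rectangles have total $\bar\mu_0$-measure at most $e^{-5}<1/100$.

Let $\cA\times\cB$ be a rectangle that is not small, so that Lemma~\ref{l_ent} applies to both of its sides. Fix $\omega$. Let $a$ and $b$ be the densities, with respect to the uniform measure on $\cZ/L_\omega$, of the syndrome of a uniform element of $\cA$ and of $\cB$. Given $\omega$, the distribution $\bar\mu_1$ is uniform on the pairs that have equal syndromes. Hence
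\[
\frac{\bar\mu_1(\cA\times\cB\mid\omega)}{\bar\mu_0(\cA\times\cB)}=\E[ab]\ge\E[\min\{a,1\}\min\{b,1\}]\ge1-\E(1-a)_+-\E(1-b)_+.
\]
The last two terms are the statistical distances of the two syndromes from uniform. Average over $\omega$. By Pinsker's inequality, concavity of the square root and Lemma~\ref{l_ent},
\[
\frac{\bar\mu_1(\cA\times\cB)}{\bar\mu_0(\cA\times\cB)}\ge1-2\sqrt{\frac{74\,d^2}{\eta^22^k}}\ge1-\frac{18\,d}{\eta\,2^{k/2}}.
\]
The acceptance probabilities differ by at most the sum of $(\bar\mu_0(\cA\times\cB)-\bar\mu_1(\cA\times\cB))_+$ over all the rectangles, and the lemma follows.
\end{proof}

\subsection*{Step 3}
A \emph{layer of type $i$} is a matrix $H_iD_h$ with $h\in\pmo^V$. Its $(y,x)$ entry is $(-1)^{x_iy_i}h(x)/\sqrt2$ if $x$ and $y$ agree outside coordinate $i$, and $0$ otherwise.

Given layers $U_0,\dots,U_{\ell-1}$ with $\ell\ge3$, define a graph $G_0$ on $\mathbb Z_\ell\times V\times\pmo$ by joining
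\begin{equation}\label{m_edge}
(t,x,b)\quad\text{to}\quad\big(t+1,\ y,\ b\cdot\sqrt2\,U_t(y,x)\big)\qquad\text{whenever }U_t(y,x)\ne0.
\end{equation}
A layer has two non-zero entries in every row and in every column. So $G_0$ is a simple $4$-regular graph on $2\ell N$ vertices. Its spectrum depends on the signs only through the product of the layers. Formally:

\begin{lemma}\label{l_graph}
Suppose that $U_{\ell-1}\cdots U_0=U(f,g)$. Let $\phi:[-1,1]\to\mathbb R$ satisfy
\begin{equation}\label{m_exp}
\phi\big(\tfrac1{\sqrt2}\cos\theta\big)=\sum_{j\ge0}a_j\cos j\theta,\qquad\sum_j|a_j|<\infty.
\end{equation}
Then
\[
\int\phi\,d\sigma_{G_0}=\beta_0-\frac12\sum_{r\ge1}a_{r\ell}\,(1-\tau_r),
\]
where $\beta_0$ depends only on $\phi$, on $m$ and on the sequence of types.
\end{lemma}

\begin{proof}
The matrix $M=A/4$ preserves the space of functions that are even in $b$ and the space of functions that are odd in $b$. Each has dimension $\ell N$. The restriction $M_+$ to the first space depends only on the types.

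Write an odd function as $b\cdot\psi_t(x)$, and define an orthogonal map $B$ by $(B\psi)_{t+1}=U_t\psi_t$. By~\eqref{m_edge}, $A$ acts on the odd functions as $\sqrt2(B+B^{-1})$. So the restriction $M_-$ satisfies $\sqrt2M_-=(B+B^{-1})/2$, and
\[
\tr T_j(\sqrt2M_-)=\tfrac12\tr(B^j+B^{-j})=\tr B^j.
\]
If $\ell$ does not divide $j$, then $B^j$ shifts the index $t$ and has trace $0$. The matrix $B^\ell$ is block-diagonal, with $\ell$ blocks that are conjugate to $U(f,g)$. So $\tr B^{r\ell}=\ell N\tau_r$. It follows that
\[
\int\phi\,d\sigma_{G_0}=\frac{\tr\phi(M_+)}{2\ell N}+\frac12\Big(a_0+\sum_{r\ge1}a_{r\ell}\tau_r\Big),
\]
which has the stated form.
\end{proof}

Call $\phi$ an \emph{$(\ell,K)$-probe of strength $a$} if it satisfies~\eqref{m_exp} with
\[
a_\ell=a>0,\qquad a_{r\ell}\ge0\ \text{ for all }r\ge1,\qquad\sum_{r\ge1}a_{r\ell}\le Ka.
\]
Each of our two problems can evaluate a probe.

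\begin{claim}\label{c_probe}
Let $\ell$ be a positive multiple of $8$.
\begin{enumerate}[label=(\roman*),noitemsep,topsep=3pt]
\item There is an $(\ell,1)$-probe of strength $1/2$ that is $2\ell$-Lipschitz.
\item Let $\alpha>0$ not be an even integer. For all large $\ell$, one of the functions $\pm|x|^\alpha$ is an $(\ell,K_\alpha)$-probe of strength $\Theta_\alpha(\ell^{-1-\alpha})$, where $K_\alpha$ depends only on $\alpha$.
\end{enumerate}
\end{claim}

\begin{proof}
(i) Take $\phi(x)=(1-2x^2)\,T_\ell(\sqrt2x)$ for $|x|\le1/\sqrt2$, and $\phi(x)=0$ elsewhere. Then
\[
\phi\big(\tfrac1{\sqrt2}\cos\theta\big)=\sin^2\theta\cos\ell\theta=\tfrac12\cos\ell\theta-\tfrac14\cos(\ell+2)\theta-\tfrac14\cos(\ell-2)\theta.
\]
The function is continuous. Since $(1-u^2)|T_\ell'(u)|\le\ell$ on $[-1,1]$, its Lipschitz constant is at most $\sqrt2(\ell+2)\le2\ell$.

(ii) The classical expansion $|\cos\theta|^\alpha=b_0+\sum_{j\ge1}b_j\cos2j\theta$ has the coefficients
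\[
b_j=\frac{2^{1-\alpha}\,\Gamma(\alpha+1)}{\Gamma(1+\frac\alpha2+j)\,\Gamma(1+\frac\alpha2-j)}
=(-1)^{j+1}\,\frac{2^{1-\alpha}\,\Gamma(\alpha+1)\sin\frac{\pi\alpha}2}\pi\cdot\frac{\Gamma(j-\frac\alpha2)}{\Gamma(j+1+\frac\alpha2)},
\]
where the second equality is the reflection formula. The sine is non-zero by our assumption on $\alpha$. The last ratio is positive for $j>\alpha/2$ and is asymptotic to $j^{-1-\alpha}$. For $\phi(x)=|x|^\alpha$ we have $a_{r\ell}=2^{-\alpha/2}b_{r\ell/2}$, and $r\ell/2$ is even. So for large $\ell$ all the $a_{r\ell}$ have the same sign, and $|a_{r\ell}|=\Theta_\alpha((r\ell)^{-1-\alpha})$. The claim follows because $\sum_rr^{-1-\alpha}$ converges.
\end{proof}

\subsection*{Step 4}
We now turn an algorithm for the spectrum into a protocol that tells $\bar\mu_1$ from $\bar\mu_0$.

\paragraph{The graph.}
Let $q\ge2$. If $h=h_1\cdots h_q$ pointwise, then
\[
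D_h=\prod_{i=1}^q(H_1)(H_1D_{h_i})
\]
is a product of $2q$ layers. We call $h_1,\dots,h_q$ the \emph{shares} of $h$. The matrix $Q$ is a product of $2k$ layers. So $U(f,g)$ is a product of
\[
\ell=8(k+q)
\]
layers of fixed types, in which each of the four diagonal factors has its own shares.

Assume that $8\ell N\le n$. Let $G$ consist of $\lfloor(n-5)/(2\ell N)\rfloor$ disjoint graphs of the form $G_0$, which we call \emph{copies}, and of a fixed $4$-regular graph on the remaining vertices.\footnote{At least five vertices remain. Place them on a cycle and join those at distance $1$ or $2$.} All copies use the same $(f,g)$, though their shares may differ. They occupy a fraction $w\ge1/2$ of the vertices.

Let $\phi$ be an $(\ell,K)$-probe of strength $a$, and set $\eta=1/(3200kK)$. By Lemma~\ref{l_graph},
\[
\int\phi\,d\sigma_G=\beta-\frac w2\sum_{r\ge1}a_{r\ell}(1-\tau_r),
\]
where $\beta$ is known in advance. All terms of the sum are non-negative. By Lemma~\ref{l_trace},
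\begin{itemize}
\item under $\mu_1$, the integral is at least $\beta-wa/8$ with probability at least $99/100$;
\item under $\mu_0$, the integral is at most $\beta-wa/4$ with probability at least $1-12/N$.
\end{itemize}
The two thresholds are at least $a/16$ apart, so an estimate with error $a/40$ decides between them.

Suppose that the players can run, on a graph $G$ for $(f,g)=X\cdot Y$, an algorithm that provides such an estimate. We allow their simulation to fail with probability $1/100$. Let $C$ be their total communication, including one bit for the decision. Their acceptance probabilities under $\bar\mu_1$ and $\bar\mu_0$ differ by at least $1/3-3/100-12/N\ge1/4$, as $N\ge256$. By Lemma~\ref{l_com},
\begin{equation}\label{m_final}
C+5\ge\frac{\eta\,2^{k/2}}{75}=\Omega\Big(\frac{2^{k/2}}{kK}\Big).
\end{equation}

\paragraph{Adversarial order.}
Take $q=2$. In every diagonal factor, let $h_1$ be the relevant half of $X$ and let $h_2$ be the relevant half of $Y$. Bob takes the edges of the layers that contain his shares, and Alice takes all other edges. Each player knows his or her edges without any communication. They can now run a two-party protocol, or a streaming algorithm with $C\le2ps$.

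\paragraph{Random order.}
We partition the edges at random, as in~\cite{CCM08}, and take $q=\lceil16\ln(200n)\rceil$. Name each edge in~\eqref{m_edge} by its copy and by the tuple $(t,x,b,y)$. The set of names does not depend on the shares. Using public coins, give each name, and each edge of the fixed part, independently to a uniformly random player.

Consider a \emph{position}, that is, a copy, one of its four diagonal factors and a point $x\in V$. There are at most $n$ positions. For each $i\le q$, the value $h_i(x)$ at this position affects exactly four edges, and these edges depend on no other value. Say that a player \emph{owns} $i$ if he or she holds all four. A given player owns no index at a given position with probability $(15/16)^q\le1/(200n)$. So, except with probability $1/100$, at every position Alice owns some index $i_A$ and Bob owns some index $i_B$. Otherwise the simulation fails.

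At each position the players publicly draw signs $\rho_1,\dots,\rho_q$, uniformly subject to $\prod_i\rho_i=1$. They set $h_i(x)=\rho_i$, except that Alice multiplies $h_{i_A}(x)$ by the relevant entry of $X$ and Bob multiplies $h_{i_B}(x)$ by the relevant entry of $Y$. Each player then knows all the edges that he or she holds. The stream consists of Alice's edges in random order, followed by Bob's edges in random order. Again $C\le2ps$.

For every partition that does not fail, the shares at the different positions are independent and uniform subject to having the right products. Compare this with the ideal experiment, which draws such shares first and then partitions and orders the edges as above. The two experiments coincide unless the partition fails. In the ideal one the order is uniformly random given the graph, so the guarantee of the algorithm applies.

\paragraph{The parameters.}
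By Claim~\ref{c_probe}(i), a solution to $\Spec_\eps$ estimates a probe of strength $1/2$ with error $2\ell\eps$. This is accurate enough if
\begin{equation}\label{m_acc}
\ell\le\frac1{160\,\eps}.
\end{equation}

For part (a), let $q=2$ and take the largest $k$ that satisfies~\eqref{m_acc} and $8\ell N\le n$. If $c$ is small, then $k$ is large. By maximality, either $k=\Omega(1/\eps)$ or $4^k=\Omega(n/\log n)$. In the first case~\eqref{m_final} gives $C=2^{\Omega(1/\eps)}$, and in the second it gives $C=\Omega(n^{1/4}/\log^2n)$.

For part (b), let $q=\lceil16\ln(200n)\rceil$ and take the largest $k$ with $8\ell N\le n$. Then $\ell=O(\log n)$, so~\eqref{m_acc} holds when $\eps\le c/\log n$. Also $4^k=\Omega(n/\log n)$, and~\eqref{m_final} gives the stated bound.

Finally, a solution to $\Sch_{\alpha,\eps}$ on a $4$-regular graph estimates $\int|x|^\alpha d\sigma_G$ with additive error $O_\alpha(\eps)$. By Claim~\ref{c_probe}(ii), this is accurate enough if $\ell\le c_\alpha\,\eps^{-1/(1+\alpha)}$ for a suitable $c_\alpha>0$. We use this condition in place of~\eqref{m_acc} and take $K=K_\alpha$. This proves Theorem~\ref{t_low}.\qed

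\section{Collecting the deficit, level by level}\label{s_ent}

It remains to prove Lemma~\ref{l_ent}. Throughout this section $X=(X',X'')$ is uniform on $\cA$, with $X',X''\in\pmo^V$. Deficits are computed with respect to $X$, for a fixed $\omega$.

\subsection*{Proof outline}
\begin{itemize}
\item In Step 1 we separate the two forests and express the syndrome through products of pairs of coordinates, grouped by levels.
\item In Step 2 we use the cuts to bound the deficit of a level by a quantity that does not involve the choice of siblings on that level.
\item In Step 3 we bound that quantity by the level-two inequality and sum over the levels.
\end{itemize}

\subsection*{Step 1}
The group $L_\omega$ is a product of two subgroups, one for each forest. Accordingly, $\syn_\omega(X)=(\Sigma',\Sigma'')$, where $\Sigma'$ is a function of $X'$ and $\Sigma''$ is a function of $X''$. By the chain rule and extra conditioning,
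\begin{equation}\label{m_split}
\Delta(\syn_\omega(X))=\Delta(\Sigma')+\Delta(\Sigma''\mid\Sigma')\le\Delta(\Sigma'\mid X'')+\Delta(\Sigma''\mid X').
\end{equation}
Each term on the right depends on one forest only. Both $S$ and $S^\perp$ are uniformly distributed, so each chain, viewed alone, is a uniformly random chain in $V$. It is therefore enough to treat the first term; the second is handled identically.

Say that a leaf is \emph{attached} to a node $v$ if it lies below $v$, or equals $v$, and no edge on the path between them is cut. A node is \emph{live} if some leaf is attached to it. In that case let $\rep(v)$ be the first such leaf in a fixed ordering of $V$, and write $\xi_v=X'(\rep(v))$. A pair of siblings $\{v,v'\}$ is \emph{active} if both are live and neither is cut from the parent. For an active pair we draw a \emph{link} between $\rep(v)$ and $\rep(v')$, and we call $\xi_v\xi_{v'}$ its \emph{check}. Let $\Sigma_j$ be the list of checks of the active pairs at level $j$, and let $\Sigma_{<j}=(\Sigma_0,\dots,\Sigma_{j-1})$.

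\begin{claim}\label{c_links}
For every $\omega$:
\begin{enumerate}[label=(\roman*),noitemsep,topsep=3pt]
\item The values of $\Sigma'$ correspond bijectively to the strings of signs $(\Sigma_0,\dots,\Sigma_{k-1})$.
\item Let $\Lambda$ be the set of live nodes at level $j$. The map $X\mapsto(X'',\Sigma_{<j},(\xi_v)_{v\in\Lambda})$ is a homomorphism from $\cZ$ onto the group of all strings of signs of that length.
\end{enumerate}
\end{claim}

\begin{proof}
By induction on $j$, the links of levels below $j$ form an acyclic graph on $V$, and the leaves attached to any live node of level $j$ form one of its trees. Indeed, a link of level $j$ joins the trees of two siblings, and it is drawn exactly when both of these trees are attached to the parent. The leaves attached to a node that is cut receive no further links.

So, after the last level, the trees of links are exactly the non-empty leaf sets of the components of the cut forest. All checks equal $1$ if and only if $X'$ is constant on each of these sets. Moreover, in an acyclic graph one may prescribe freely the product of the signs along every edge, together with the sign of one vertex in every tree. This gives (i). It also gives (ii), as the leaves $\rep(v)$ for $v\in\Lambda$ lie in different trees formed by the links below level $j$.
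\end{proof}

By part (i) and the chain rule,
\begin{equation}\label{m_levels}
\Delta(\Sigma'\mid X'')=\sum_{j=0}^{k-1}\Delta(\Sigma_j\mid X'',\Sigma_{<j}).
\end{equation}

\subsection*{Step 2}
Fix $j<k$. Fix also $S_0,\dots,S_j$ and the cuts of all nodes of levels below $j$. This determines the set $\Lambda$ of live nodes at level $j$, the leaves $\rep(v)$ for $v\in\Lambda$, and $\Sigma_{<j}$ as a function of $X$. Two independent choices remain that affect $\Sigma_j$.
\begin{itemize}
\item The quotient $S_{j+1}/S_j$ is spanned by a uniformly random non-zero element of $V/S_j$. So any two distinct nodes of level $j$ are siblings with probability $1/(N_j-1)$, where $N_j=2^{2k-j}$.
\item The set $T\subseteq\Lambda$ of live nodes that are not cut contains each node of $\Lambda$ independently with probability $1-\eta$.
\end{itemize}
For $T'\subseteq\Lambda$ and distinct $v,v'\in\Lambda\setminus T'$, put
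\[
\delta_{T'}(v,v')=\Delta\big(\xi_v\xi_{v'}\ \big|\ X'',\ \Sigma_{<j},\ (\xi_u)_{u\in T'}\big).
\]
These numbers do not depend on $S_{j+1}$.

The active pairs are disjoint subsets of $T$. So if $\{v,v'\}$ is active, then every other check of level $j$ is a function of $(\xi_u)_{u\in T\setminus\{v,v'\}}$. By the chain rule and extra conditioning,
\[
\Delta(\Sigma_j\mid X'',\Sigma_{<j})\le\sum_{\{v,v'\}\text{ active}}\delta_{T\setminus\{v,v'\}}(v,v').
\]
Averaging over $S_{j+1}$ and $T$, we get
\[
\E\,\Delta(\Sigma_j\mid X'',\Sigma_{<j})\le\frac1{N_j-1}\sum_{\{v,v'\}\subseteq\Lambda}\E_T\,\delta_{T\setminus\{v,v'\}}(v,v').
\]
Here the conditioning still varies with the pair, and this is where the noise is needed. The event that both $v$ and $v'$ are cut has probability $\eta^2$, and it is independent of $T\setminus\{v,v'\}$. On this event $T\setminus\{v,v'\}=T$. Therefore
\begin{equation}\label{m_level}
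\E\,\Delta(\Sigma_j\mid X'',\Sigma_{<j})\le\frac1{\eta^2(N_j-1)}\ \E_T\sum_{\{v,v'\}\subseteq\Lambda\setminus T}\delta_T(v,v').
\end{equation}

\subsection*{Step 3}
Fix $T$. All terms of the inner sum in~\eqref{m_level} are now conditioned on the same variable
\[
W=\big(X'',\ \Sigma_{<j},\ (\xi_u)_{u\in T}\big).
\]
By Claim~\ref{c_links}(ii), the pair $(W,(\xi_v)_{v\in\Lambda\setminus T})$ is the image of $X$ under a surjective homomorphism. Since $|\cA|\ge e^{-d}|\cZ|$, each of its values has at most $e^d$ times the uniform probability. By Claim~\ref{c_two}, the inner sum is at most $37d^2$.

This bound holds for all the choices that were fixed in Step 2. Substituting it into~\eqref{m_level} and~\eqref{m_levels}, and using $N_j-1\ge N_j/2$, we obtain
\[
\E_\omega\,\Delta(\Sigma'\mid X'')\le\frac{37d^2}{\eta^2}\sum_{j=0}^{k-1}2^{1+j-2k}\le\frac{74\,d^2}{\eta^2\,2^k}.
\]
The second term of~\eqref{m_split} has the same bound, and Lemma~\ref{l_ent} is proved.\qed

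\section{Discussion}

Reading the whole graph many times does not free a classical algorithm from the exponential cost of approximating its spectrum, while a small quantum memory does. For the energy of a $4$-regular graph, approximated within $1\pm c/\log^2n$, the gap in $p\cdot s$ is likewise between poly-logarithmic and polynomial.

Our bounds are not tight in every respect, and the following questions remain.
\begin{itemize}
\item What is the right exponent for the Schatten norms? For the energy of $4$-regular graphs we have proved a lower bound of $2^{\Omega(1/\sqrt\eps)}$, whereas~\cite{CKSV18} gives $2^{O(1/\eps)}\log n$.
\item Can $n^{1/4}$ be raised to $n^{1-o(1)}$ when $\eps$ is inverse poly-logarithmic? Our instances cannot show this, as a birthday search finds a period of $f$ after reading $\tilde O(N^{1/4})$ of its values.
\item Is there a standard \emph{graph} problem for which a \emph{single} quantum pass is exponentially better than any number of classical passes? Our algorithm makes $\Theta(1/\eps)$ passes.
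\end{itemize}

\end{document}
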